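\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title{The Helmholtz--Lie problem for Lorentzian length spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theorem of Wang and Tits determines the locally compact geodesic metric spaces in which any two pairs of points at the same distance are congruent. We solve the corresponding problem for globally hyperbolic Lorentzian length spaces, with no assumption on smoothness or dimension. The two-point homogeneous spaces are the coverings of de Sitter space and the spaces obtained from the real line by iterating an explicit extension, which is governed by a matrix function increasing in the Loewner order. In contrast to the metric case, some of them are not Finsler manifolds. Moreover, we prove that Minkowski space and the coverings of de Sitter space are the only three-point homogeneous spaces.
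\end{abstract}

\section{Introduction}
A metric space is said to be two-point homogeneous if for any two pairs of points at the same distance there is an isometry carrying the first pair to the second. The problem of determining the spaces with such mobility goes back to Helmholtz and Lie. After the work of Busemann \cite{Bu1}, it was solved by Wang \cite{Wan} and Tits \cite{Tit}: a locally compact geodesic two-point homogeneous space is a Euclidean space or a Riemannian symmetric space of rank one. See Freudenthal's survey \cite{Fr1} for the history, and \cite{LP} for recent work on homogeneous metric spaces.

We consider the same problem when the distance is proper time. The synthetic study of such distances, and of their groups of motions, was begun by Busemann \cite{Bu2}, and it has grown into the theory of Lorentzian length spaces \cite{KS,BMS}. Let $X$ be a nonempty, connected, locally compact, second countable Hausdorff space, and let $d:X\times X\to[0,\infty)$ be continuous. We write $x\ll y$ if $d(x,y)>0$, and denote by $\Omega$ the set of all such pairs. Put $I^+(x)=\{y: x\ll y\}$ and $I^-(y)=\{x:x\ll y\}$. The sets $I(x,y)=I^+(x)\cap I^-(y)$ are called diamonds. We call $X$ a \emph{spacetime} if the following hold.
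\begin{itemize}
\item[(S1)] If $x\ll y\ll z$, then $d(x,z)\ge d(x,y)+d(y,z)$.
\item[(S2)] The diamonds are relatively compact and cover $X$.
\item[(S3)] If $d(x,\cdot)=d(y,\cdot)$ and $d(\cdot,x)=d(\cdot,y)$, then $x=y$.
\item[(S4)] If $x\ll z$, then $d(x,y)=d(y,z)=d(x,z)/2$ for some $y$.
\end{itemize}
The first three conditions define the Lorentzian metric spaces without chronological boundary of Bykov, Minguzzi and Suhr \cite{BMS}, and they express global hyperbolicity. The last one holds whenever chronologically related points are joined by maximizing curves. Every connected globally hyperbolic Lorentzian manifold is a spacetime.

A homothety is a homeomorphism that multiplies $d$ by a positive constant, and it is an isometry if the constant is $1$. A spacetime is \emph{two-point homogeneous} if its isometries act transitively on $\Omega_t=\{(x,y):d(x,y)=t\}$ for every $t>0$. The simplest example is the line $\R$ with $d(s,t)=(t-s)_+$. Other examples are Minkowski space and de Sitter space $\dS_n$, $n\ge2$, which is the quadric of unit spacelike vectors in $\R^{1,n}$. The latter has nontrivial connected coverings only when $n=2$.

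To describe the remaining examples, let $\Sym_m$, $m\ge0$, be the space of real symmetric $m\times m$ matrices. We write $A<B$ if $B-A$ is positive definite. Let $(X',d')$ be a spacetime with a group $\Gamma$ of homotheties that is transitive on the set of all pairs $x\ll y$. Let $0<a<1$, and let $\Phi:X'\to\Sym_m$ be a continuous map such that
\begin{equation}\label{datum}
x\ll y\ \Rightarrow\ \Phi(x)<\Phi(y),\qquad \Phi(gx)=R_g\Phi(x)R_g^t+\Psi_g\quad(g\in\Gamma),
\end{equation}
for some $R_g\in GL_m(\R)$ and $\Psi_g\in\Sym_m$. The \emph{Siegel extension} of $X'$ by $(\Phi,a)$ is $X=X'\times\R^m\times\R$, where the distance from $(x,u,s)$ to $(y,v,t)$ is
\begin{equation}\label{siegel}
d'(x,y)^a\Bigl(t-s-\bigl\langle(\Phi(y)-\Phi(x))^{-1}(v-u),\,v-u\bigr\rangle\Bigr)_+^{1-a}
\end{equation}
if $x\ll y$, and $0$ otherwise. A \emph{Siegel spacetime} is a space obtained from the line by finitely many Siegel extensions, possibly none.

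Here is our main result.

\begin{theorem}\label{main}
For a spacetime $X$ the following conditions are equivalent.
\begin{itemize}
\item $X$ is two-point homogeneous.
\item $X$ is homothetic to a covering of a de Sitter space or to a Siegel spacetime.
\end{itemize}
\end{theorem}

The answer is much richer than in the metric case. When all the maps $\Phi$ are linear, the construction is the recursion of Vinberg and Rothaus for homogeneous convex cones \cite{Vi2,Rot}, and it gives flat Finsler spacetimes. Nonlinear maps $\Phi$ cannot be avoided. In every dimension $n\ge4$ they give two-point homogeneous spacetimes whose causal curves are all tangent to a proper subbundle of the tangent bundle.

One more point removes all these examples. We call $X$ \emph{three-point homogeneous} if any two chains $x\ll y\ll z$ with the same three distances are related by an isometry.

\begin{theorem}\label{three}
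A spacetime is three-point homogeneous if and only if it is homothetic to the line, to a Minkowski space, or to a covering of a de Sitter space.
\end{theorem}

For smooth Lorentzian manifolds it is classical that such mobility forces constant curvature, see \cite{Wol,ONe}. Freudenthal \cite{Fr2} treated an indefinite version of the space problem under a different system of axioms. Bogoslovsky \cite{Bog} found flat Finsler spacetimes in which all observers are equivalent, and Minguzzi \cite{Min} studied this property for the tangent spaces of affine sphere spacetimes. Berestovskii and Gichev \cite{BG} studied left-invariant metrized orders on groups, and Beden \cite{Bed} recently proved that left-invariant intrinsic Lorentzian distances on Lie groups are given by a cone and an antinorm. As far as we know, the two-point homogeneous spaces had not been determined even among Finsler spacetimes.

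In the second section we check that the listed spaces are two-point homogeneous. In the third we show that a two-point homogeneous spacetime is a homogeneous manifold and that its tangent cone is a homogeneous convex cone. We then prove that either the isometry group is semisimple, which leads to de Sitter space, or its nilradical is transitive. In the latter case we split off a Heisenberg group and obtain formula (\ref{siegel}). The crucial step there is a weight argument for $\mathfrak{sl}_2$. The last section contains the proof of Theorem \ref{three} and examples.

\section{From Siegel extensions to two-point homogeneity}\label{easy}
Minkowski and de Sitter spaces are three-point homogeneous by Witt's theorem. So are the coverings of $\dS_2$, because isometries lift and each $I^+(x)\subset\dS_2$ is simply connected. By (S4), three-point homogeneity implies two-point homogeneity. The following statement therefore completes the easier implication of Theorem \ref{main}.

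\begin{proposition}\label{construction}
A Siegel extension is a spacetime, and its homotheties are transitive on $\Omega$. Any two points of a Siegel spacetime have a common point in their futures.
\end{proposition}
\begin{proof}
The translations in $u$ and $s$ preserve (\ref{siegel}), and so do the maps
\begin{equation}\label{boost}
(x,u,s)\mapsto\bigl(x,\ u+\Phi(x)l,\ s+2\langle l,u\rangle+\langle\Phi(x)l,l\rangle\bigr),\qquad l\in\R^m.
\end{equation}
The maps $(x,u,s)\mapsto(gx,\lambda R_gu,\lambda^2s)$, where $g\in\Gamma$ and $\lambda>0$, are homotheties. Together they carry every pair in $\Omega$ to $((x,0,0),(y,0,1))$, for one fixed pair $x\ll y$.

This pair has the midpoint $(w,0,1/2)$, where $w$ is a midpoint of $x$ and $y$. A point $(w,u,s)$ of its diamond satisfies $w\in I(x,y)$ and
\[
0\le\langle(\Phi(y)-\Phi(x))^{-1}u,u\rangle\le\langle(\Phi(w)-\Phi(x))^{-1}u,u\rangle<s<1 .
\]
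So diamonds are relatively compact, and they clearly cover $X$. The distance is continuous, since it is bounded by $d'(x,y)^a|t-s|^{1-a}$. Condition (S1) follows from H\"older's inequality and the subadditivity of
\[
(A,u)\mapsto\langle A^{-1}u,u\rangle=\sup_l\,\bigl(2\langle l,u\rangle-\langle Al,l\rangle\bigr),\qquad A>0.
\]
Letting $t\to\pm\infty$, we recover $d'(x,\cdot)$ and $d'(\cdot,x)$, hence $x$, from the distance functions of $(x,u,s)$. For $y\gg x$ we then recover the quadratic function of $v$ in (\ref{siegel}), which determines $u$ and $s$. This proves (S3). The last assertion follows by induction, on taking $t$ large.
\end{proof}

\section{From two-point homogeneity to homogeneous cones}\label{cones}
From now on $X$ is a two-point homogeneous spacetime. As in \cite{BMS}, we write $x\le y$ if $d(\cdot,x)\le d(\cdot,y)$ and $d(y,\cdot)\le d(x,\cdot)$. This is a closed partial order containing $\ll$, and (S1) holds for $x\le y\le z$. By (S2), the points lying between two points of a given compact set form a relatively compact set. A geodesic is a continuous curve with $d(\gamma(s),\gamma(t))=t-s$ for $s\le t$.

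\begin{lemma}\label{strict}
If $x\ll y\le z$ and $y\neq z$, then $d(x,y)<d(x,z)$, and similarly with time reversed. Every pair in $\Omega$ is joined by a geodesic, and every geodesic segment can be prolonged indefinitely in both directions. The spaces $X$ and $I^+(x)$ are path-connected, and $\Omega$ is connected.
\end{lemma}
\begin{proof}
Suppose $d(x,y)=d(x,z)=t$. By homogeneity, every point of the sphere $\{w:d(x,w)=t\}$ lies strictly above another point of this sphere. But the part of the sphere below $z$ is compact and hence has a minimal element, a contradiction.

Let $d(x,y)=\ell>0$. Repeated midpoints define a map $\gamma$ on the dyadic points of $[0,\ell]$ with $d(\gamma(s),\gamma(t))=t-s$ for $s\le t$. Any two limit points of $\gamma(s)$ as $s\to t$ are comparable, and they have the same distance from $x$ and the same distance to $y$. So they coincide, and $\gamma$ extends to a geodesic.

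If $w$ is the midpoint, an isometry taking $(x,w)$ to $(w,y)$ takes $y$ to a point at distance at least $3\ell/2$ from $x$. Thus there are arbitrarily long geodesics. By homogeneity, any pair is the pair of endpoints of a middle portion of such a geodesic. By (S1), this portion can be replaced by any geodesic with the same endpoints. This gives the prolongation.

Two points of $I^+(x)$ lie in the future of any point of $I^+(x)$ close enough to $x$, so $I^+(x)$ is path-connected. These open sets cover $X$, so $X$ is path-connected. Finally, the projection $\Omega\to X$ is open and has connected fibres.
\end{proof}

We give the isometry group $\hat G$ the topology of locally uniform convergence of the maps and their inverses.

\begin{lemma}\label{proper}
The group $\hat G$ is locally compact and acts properly on $\Omega$.
\end{lemma}
\begin{proof}
Suppose that $(x_k,y_k)$ and $(g_kx_k,g_ky_k)$ converge in $\Omega$. We must find a convergent subsequence of $(g_k)$. Call $w$ bounded if $\{g_kw\}$ is relatively compact, and let $\mathcal U$ be the interior of the set of bounded points. It contains $I(\lim x_k,\lim y_k)$.

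Fix $s>0$, a pair $(p,q)\in\Omega_s$ and a compact neighbourhood $\mathcal N$ of $q$. By Lemma \ref{strict} there is $\varepsilon>0$ such that $d(p,w)>s+\varepsilon$ for all $w\in\partial\mathcal N$ with $w\ge q$. If $\gamma_k$ are geodesics with $(\gamma_k(0),\gamma_k(s))\to(p,q)$, it follows that $\gamma_k([s,s+\varepsilon])\subset\mathcal N$ for large $k$. By homogeneity the same $\varepsilon$ serves for all pairs in $\Omega_s$, with suitable neighbourhoods. Proceeding in steps of length $\varepsilon$, we see that all points of a geodesic are bounded as soon as those of an initial segment are. Thus $I^+(w)\subset\mathcal U$ for $w\in\mathcal U$, and likewise $I^-(w)\subset\mathcal U$. So $\mathcal U$ contains every diamond that it meets, and $\mathcal U=X$.

The same applies to $(g_k^{-1})$. Pass to a subsequence for which $g_k$ and $g_k^{-1}$ converge on a countable dense set. If $w_k\to w$, then $\{g_kw_k\}$ is relatively compact. For $p$ in the dense set, each of its limit points $w'$ satisfies $d(p,w')=d(\lim g_k^{-1}p,w)$ and $d(w',p)=d(w,\lim g_k^{-1}p)$. By (S3), $w'$ depends only on $w$. Hence $g_k$, and similarly $g_k^{-1}$, converges locally uniformly, and the limit is an isometry.
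\end{proof}

\begin{lemma}\label{lie}
The group $\hat G$ is a Lie group. Its identity component $G$ is transitive on $X$ and on every $\Omega_t$. On $\Omega$ we have $d=\psi\circ f$, where $f:\Omega\to\R$ is a smooth invariant submersion and $\psi:\R\to(0,\infty)$ is an increasing homeomorphism.
\end{lemma}
\begin{proof}
By the Gleason--Yamabe theory \cite{MZ}, $G$ has a largest compact normal subgroup $J$, and $G/J$ is a Lie group. The group $J$ is normal in $\hat G$. Call $(x,y)\in\Omega$ maximal if $d(x,jy)\le d(x,y)$ for all $j\in J$. This property is $\hat G$-invariant, and by compactness there are maximal pairs at arbitrarily large distance. If $(x,y)$ is maximal and $w\ne x$ lies on a geodesic from $x$ to $y$, then $(x,w)$ is maximal, because $x\ll jw$ implies $d(x,jw)+d(w,y)\le d(x,jy)$. Hence all pairs are maximal.

It follows that $d(x,jy)/d(x,y)$ takes only the values $0$ and $1$ on $J\times\Omega$. Since $\Omega$ is connected, it is identically $1$ on $\Omega$ for $j$ near the identity. Letting $x\to y$ gives $y\le jy$, and likewise $y\le j^{-1}y$. So $j=1$. Thus $J$ is finite and $G$ is a Lie group.

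The group $\hat G$ is transitive on $X$. Paths in a coset space of a locally compact group lift to the group (see \cite{HK}), so $G$ is transitive too, and $X$ is a manifold. A second countable locally compact group acting effectively and transitively on a connected manifold is a Lie group \cite{MZ,HK}.

The map $d:\Omega\to(0,\infty)$ is open by Lemma \ref{strict}, so it identifies $\Omega/\hat G$ with an open interval. By the slice theorem every slice is then a line with trivial action, and $\Omega\to\Omega/\hat G\cong\R$ is a smooth fibre bundle. Its fibres are connected because $\Omega$ is.
\end{proof}

Fix $o\in X$. Let $H\subset G$ be its stabilizer, $V=T_oX=\fg/\fh$ and $n=\dim X$. For $\zeta\in\fg$ we denote by $\zeta\cdot x$ the corresponding tangent vector at $x$, and by $\fg_x$ the isotropy algebra. The next lemma is the version for homogeneous spaces of a construction known for groups \cite{BG,Bed}.

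\begin{lemma}\label{cone}
There are a closed pointed convex cone $C\subset V$ and an upper semicontinuous, concave, positively homogeneous function $F:C\to[0,\infty)$, both invariant under all isometries fixing $o$, with the following properties. Transport them by $G$, and call a Lipschitz curve causal if its velocity lies in the cone almost everywhere.
\begin{enumerate}
\item If $\sigma$ is a causal curve from $x$ to $y$, then $x\le y$ and $\int F(\dot\sigma)\le d(x,y)$.
\item Every geodesic segment can be reparametrized as a causal curve $\sigma$. Its original parameter becomes a Lipschitz function with derivative $F(\dot\sigma)$ almost everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
In a chart centred at $o$, let $C$ consist of the limits $v=\lim y_k/t_k$ with $y_k\ge o$ and $t_k\downarrow0$. Let $F(v)$ be the supremum of $\limsup d(o,y_k)/t_k$ over all such sequences. Then $C$ is closed and $F$ is upper semicontinuous. If $\zeta\cdot o=v$, we can write $y_k=\exp(t_k\zeta_k)o$ with $\zeta_k\to\zeta$. Taking the $\lfloor t/t_k\rfloor$th powers of these group elements and using (S1), we get
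\begin{equation}\label{ray}
o\le\exp(t\zeta)o,\qquad d(o,\exp(t\zeta)o)\ge tF(v),\qquad t\ge0 .
\end{equation}
Hence $F$ is finite and $C$ is pointed. The points $\exp(t\zeta)\exp(t\zeta')o$ show that $C$ is convex and $F$ is concave.

For (1), lift $\sigma$ to a Lipschitz curve $g$ in $G$, and replace $g^{-1}\dot g$ by its averages over the intervals of a fine partition. Apply (\ref{ray}) and Jensen's inequality, and pass to the limit.

For (2), the definition of $C$ and $F$ and homogeneity give, in a small chart about any point, a linear function $\ell$ with $\ell(y-x)\ge|y-x|+d(x,y)$ whenever $x\le y$. Use $\ell$ as the local parameter on the geodesic. Then the curve is causal, and the original parameter is Lipschitz with derivative at most $F(\dot\sigma)$. Equality follows from (1).
\end{proof}

Let $E$ be the linear span of $C$, and $C^\circ$ the interior of $C$ in $E$. Since causal curves from $o$ fill an open set,
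\begin{equation}\label{generate}
\text{no proper subalgebra of $\fg$ contains }\{\zeta:\zeta\cdot o\in E\}.
\end{equation}
The same holds for the Lie algebra of any transitive subgroup of $G$. Also $F\not\equiv0$, so $F>0$ on $C^\circ$. Monotonicity and semicontinuity give $F(v)=\lim_{\varepsilon\downarrow0}F(v+\varepsilon w)$ for $v,w\in C$.

We identify $V^*$ with the annihilator of $\fh$ in $\fg^*$, and put
\[
\cD=\{q\in V^*: q>0\text{ on }C\setminus\{0\}\},\qquad F^*(q)=\max\{\lambda:q\ge\lambda F\text{ on }C\}.
\]
The function $F^*$ is positive, concave and homogeneous on the open convex cone $\cD$. So $O=\{q\in\cD:F^*(q)=1\}$ is contractible.

\begin{proposition}\label{momentum}
The function $d$ is smooth on $\Omega$. For $x\ll y$ define $\mu(x,y)\in\fg^*$ by $\mu(x,y)(\zeta)=\partial_yd(x,y)(\zeta\cdot y)$.
\begin{enumerate}
\item The kernel of $\mu(x,y)$ is $\fg_x+\fg_y$, and all pairs on a geodesic give the same functional.
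\item For each $t>0$, the map $y\mapsto\mu(o,y)$ is an $H$-equivariant homeomorphism of $\{y:d(o,y)=t\}$ onto $O$.
\item Let $\mu=\mu(o,y)$, let $\fg_\mu$ be its coadjoint isotropy algebra, and let $K$ be the compact stabilizer of $(o,y)$. Then $\fg_\mu=\fk\oplus\R\xi$ with $\mu(\xi)=1$. For every such $\xi$, the curve $\exp(t\xi)o$ is the unique geodesic from $o$ through $y$.
\end{enumerate}
\end{proposition}
\begin{proof}
The covector $\partial_yf(x,y)$ is nonnegative on the cone at $y$. If it vanishes on a vector $w$ of this cone, then $w=\zeta\cdot y$ with $\zeta\in\fg_x$. The curve $\exp(t\zeta)y$ is causal and $d(x,\cdot)$ is constant on it, so $w=0$ by Lemma \ref{strict}.

Take a long geodesic, reparametrized as a causal curve $\sigma(\tau)$ with original parameter $t(\tau)$. Choose a point $y=\sigma(\tau_0)$ near its end where $\dot\sigma$ exists and $\dot t=F(\dot\sigma)>0$. For each earlier point $x$ on it, $\psi(f(x,\sigma(\tau)))-t(\tau)$ is constant near $\tau_0$. Hence $\psi$ is differentiable at $f(x,y)$, with
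\[
\psi'(f(x,y))=\dot t(\tau_0)\big/\partial_yf(x,y)(\dot\sigma(\tau_0)).
\]
Varying $x$, we see that $\psi$ is $C^1$ and $\psi'>0$. So $\mu(x,y)$ is defined and nonzero. Its kernel is as stated because the spheres about $x$ are orbits. If $x,y,z$ lie on a geodesic in this order, then $d(x,\cdot)+d(\cdot,z)$ has a local maximum at $y$, which by invariance of $d$ means $\mu(x,y)=\mu(y,z)$. Together with prolongation this gives (1).

As a covector at $y$, $\mu(x,y)$ dominates $F$ by (\ref{ray}) and (S1), with equality at $\dot\sigma(\tau_0)$. By (1) and homogeneity, $\mu(o,\cdot)$ thus maps every sphere about $o$ onto one and the same orbit $H\mu\subset O$. The function $F^*$ is smooth on the orbit $\R_+H\mu$, and $1/\psi'(f(x,o))=F^*(\partial_yf(x,o))$. A smooth map with values in an orbit is smooth as a map into that orbit. Therefore $\psi$ and $d$ are smooth.

The set $Y=\{y\gg o:\mu(o,y)=\mu\}$ is a closed submanifold of $I^+(o)$ of dimension $k=n-\dim H\mu\ge1$. If $go\in Y$, then $g^{-1}\mu\in H\mu$, so $Y\subset G_\mu o$. Since $\mu$ vanishes on $\fh$, the orbit $H\mu$ is isotropic in the coadjoint orbit $G\mu$. Hence
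\[
\dim G_\mu o=n-\dim G\mu+\dim H\mu\le k,
\]
and $Y$ is open in $G_\mu o$. Let $y\in Y$ and $\zeta\in\fg_\mu$ with $\mu(\zeta)\ge0$. The curve $\exp(s\zeta)y$, $s\ge0$, stays in $Y$ as long as it stays in $I^+(o)$, and there $d(o,\exp(s\zeta)y)=d(o,y)+s\mu(\zeta)$. So it stays in $Y$ forever. Let $y\to o$ along a geodesic. If $\mu(\zeta)=0$, we obtain $o\le\exp(\pm s\zeta)o$, so $\zeta\in\fh$. Consequently $k=1$ and $\fg_\mu=\fh_\mu\oplus\R\xi$ with $\mu(\xi)=1$. For $\zeta=\xi$ we find that $\exp(s\xi)o$, $s>0$, is a geodesic in $Y$.

As $k=1$, the set $\R_+H\mu$ is open in $\cD$. We show that it is closed in $\cD$. Let $\mu_j\in H\mu$ converge to $q\in O$. The geodesic $\gamma_j$ just constructed for $\mu_j$ satisfies $\mu_j(\dot\gamma_j)=1$. Since $q$ is positive on $C\setminus\{0\}$, the speeds of the $\gamma_j$ are uniformly bounded in a fixed neighbourhood of $o$ for large $j$. For small $\varepsilon$ a subsequence of $\gamma_j(\varepsilon)$ therefore converges to some $y\gg o$, and $\mu(o,y)=q$. Thus $H\mu=O$.

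Each sphere is connected and covers the contractible manifold $O$. This proves (2) and $H_\mu=K$. The uniqueness in (3) follows from (1) and (2).
\end{proof}

In particular, $\R_+H$ is transitive on the interior of the dual cone of $C$ in $E^*$. By Vinberg's equivariant bijection between an open cone and its dual \cite{Vi2}, it is transitive on $C^\circ$. Also, every $I^+(x)$ is contractible.

\begin{lemma}\label{cover}
The universal cover $\tilde X$ is a two-point homogeneous spacetime, with the lifted cones and function $F$. Distinct points over the same point of $X$ have disjoint futures.
\end{lemma}
\begin{proof}
For $\tilde x$ over $x$, choose $w\ll x$ and take the sheet over $I^+(w)$ that contains $\tilde x$. Put $\tilde d(\tilde x,\tilde y)=d(x,y)$ for $\tilde y$ in this sheet, and $0$ elsewhere. The choice of $w$ is immaterial, since $\{x\}\cup I^+(x)$ is connected. One sheet serves for all its points $\tilde x$, and it contains the closures of their futures. So continuity, (S1), (S2), (S4) and the last assertion are inherited from $X$. Two points with the same distance functions project to points with the same future. These are comparable in both directions, hence equal, and (S3) follows from the last assertion. Finally, isometries lift.
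\end{proof}

\emph{Until the proof of Theorem \ref{main} we assume that $X$ is simply connected.} Then $H$ is connected.

\begin{lemma}\label{triangular}
The group $H$ has a connected subgroup $T=A\ltimes T_u$ that is transitive on every sphere about $o$ and is triangular over $\R$ in the adjoint representation. Here $A$ is a vector group that acts diagonalizably, and $T_u$ is unipotent.
\end{lemma}
\begin{proof}
Let $Q$ be the identity component of the group of automorphisms of $\fg$ that preserve $\fh$ and $C$ and multiply $F$ by a constant. Since $X$ is simply connected, $Q$ acts on $X$, and it does so by homotheties in view of Lemma \ref{cone}. For $h\in H$, the element $\Ad h\in Q$ acts as $h$.

The automorphism group of a homogeneous cone is open in a real algebraic group \cite{Vi3}. The differential of $\log F$ at $v\in C^\circ$ depends rationally on $v$, since it vanishes on $\fh v$ and equals $1$ on $v$. Hence $Q$ is the identity component of a real algebraic group. It follows that $Q=T_1K_1$, with $K_1$ compact and connected and $T_1$ the identity component of a triangular algebraic group \cite{Vi1}. Let $T$ be the subgroup of $T_1$ preserving $F$. It has the stated form, and $H=TK_1$. As $H/K$ is contractible, $K$ is a maximal compact subgroup of $H$ and contains a conjugate of $K_1$. So $T$ is transitive on $H/K$.
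\end{proof}

Let us recall Vinberg's normal decomposition \cite{Vi2} for the connected triangular group $\R_+T|_E$, which is transitive on $C^\circ$. There is a basis $\varepsilon_1,\dots,\varepsilon_r$ of the dual of the Lie algebra of $\R_+A|_E$ with the following properties.
\begin{itemize}
\item $E=\bigoplus_{i\le j}E_{ij}$, where $E_{ij}$ has weight $(\varepsilon_i+\varepsilon_j)/2$. Moreover $E_{ii}=\R e_i$ with $e_i\in C$ and $e=\sum e_i\in C^\circ$.
\item $\ft_u|_E=\bigoplus_{i<j}\ft_{ij}$, where $\ft_{ij}$ has weight $(\varepsilon_j-\varepsilon_i)/2$. The map $l\mapsto le_i$ is a bijection of $\ft_{ij}$ onto $E_{ij}$, and $l^2e_i$ is a positive multiple of $e_j$ when $l\ne0$.
\end{itemize}
We normalize $F(e)=1$. Then $F(\sum t_ie_i)=\prod t_i^{s_i}$ for $t_i>0$, where $s_i\ge0$ and $\sum s_i=1$, and $\fa|_E$ is the kernel of $\sum s_i\varepsilon_i$. In fact
\begin{equation}\label{positive}
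s_i>0\quad\text{for all }i .
\end{equation}
Indeed, if $s_i=0$, then $F(e-e_i)=1$, and a nontrivial one-parameter subgroup of $A$ fixes $e-e_i$. It fixes some lift $\zeta\in\fg$ of this vector, and hence the pair $o\ll\exp(\zeta)o$. This contradicts Lemma \ref{proper}.

If $r=1$, then $V=E$ is one-dimensional by (\ref{generate}), and $X$ is the line. In the next two sections we assume $r\ge2$.

\section{Properties of the isometry group}\label{group}
We say that $X$ is Lorentzian if $E=V$ and $C^\circ$ is the future cone of a Lorentzian quadratic form that equals $F^2$ there. This case is classical, and we include the short argument.

\begin{lemma}\label{lorentzian}
If $X$ is Lorentzian, then it is homothetic to Minkowski space or to the universal cover of de Sitter space.
\end{lemma}
\begin{proof}
The group $G$ is transitive on future unit vectors, so the sectional curvatures of timelike planes are bounded. Hence the curvature is constant \cite[Proposition 8.28]{ONe}. The developing map to the simply connected model is equivariant, so it is a covering of an open orbit. This orbit contains all timelike geodesics through its points, so it is the whole model. Anti-de Sitter space is excluded because its long timelike geodesics do not maximize.
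\end{proof}

Put $\Sigma=\{g\in G:o\ll go\}$. This is an open semigroup, and by Proposition \ref{momentum} it is the union of the double cosets $H\exp(t\xi)H$, $t>0$. Recall that an open subsemigroup of a connected group is the whole group if it meets a compact subgroup.

\begin{proposition}\label{semisimple}
If $\fg$ is semisimple, then $X$ is Lorentzian.
\end{proposition}
\begin{proof}
The Killing form $\kappa$ is negative definite on $\fk$. The element of $\fg$ dual to $\mu$ belongs to $\fg_\mu$ and is orthogonal to $\fk$. So we may choose $\xi$ with $\mu=b\,\kappa(\xi,\cdot)$, $b\neq0$. Then $\kappa(\xi,\xi)\ne0$, and $\fk\oplus\R\xi$ is the centralizer of $\xi$. The nilpotent and the hyperbolic parts of $\xi$ commute with this centralizer. They are therefore orthogonal to $\fk$ and lie in $\R\xi$. Thus $\xi$ is elliptic or hyperbolic.

If $\xi$ were elliptic, we would have $\Ad\Sigma=\Ad G$. Some central element $g$ would then satisfy $o\ll go$, and $H$ would fix $go$. This is impossible for $n\ge2$. Hence $\xi$ is hyperbolic. The form of its centralizer shows that $\fg$ has real rank one and
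\[
\fg=\fk\oplus\R\xi\oplus\fg_{\alpha}\oplus\fg_{-\alpha}\oplus\fg_{2\alpha}\oplus\fg_{-2\alpha}.
\]
In real rank one, the $\fk$-module $\fg_\alpha$ is irreducible, and $\fg_{2\alpha}$ is zero or irreducible of a different dimension \cite{Kos}. The submodule $L=\fh/\fk$ is Lagrangian in the symplectic $\fk$-module $\fg/\fg_\mu$. So $L\cong\fg_\alpha\oplus\fg_{2\alpha}$ is multiplicity free.

Let $D$ be the operator induced by $\ad\xi$ on $\fg/\fg_\mu$. Put $L_1=L\cap D^{-1}L$ and $L_2=L_1\cap D^{-1}L_1$. Then $D$ embeds the module $L_1/L_2$ in $L/L_1$, which forces $L_1=L_2$. Thus $L_1$ is $D$-invariant, and its preimage in $\fh$ fixes $\exp(\xi)o$. Hence $L_1=0$.

This means that the orbit $\R_+Hv$ of $v=\xi\cdot o$ is open in $V$. So $E=V$ and $v\in C^\circ$. The Killing form gives a symmetric $H$-equivariant map $\beta:V^*\subset\fg^*\cong\fg\to V$ with $\beta\mu=bv$. It is onto, and $b\langle\beta^{-1}w,w\rangle=F(w)^2$ for $w=v$, hence for all $w\in C^\circ$. This nondegenerate form is Lorentzian because $F$ is concave. An open orbit of a group of isometries of hyperbolic space is the whole space, so $C^\circ$ is the entire future cone.
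\end{proof}

We shall use the theory of the flag type of a semigroup, due to San Martin and Tonelli \cite{ST}, see also \cite{SM}. Let $S$ be a connected semisimple Lie group with trivial centre and no compact factors, and let $\Pi\ne S$ be a nonempty open subsemigroup. Then there are a flag manifold of $S$ of positive dimension, a nonempty compact subset $\Lambda$ of it, and a split regular element $h\in\Pi$ with the following properties: $\overline{\Pi w}=\Lambda$ for all $w\in\Lambda$, and $\Lambda$ lies in the open Bruhat cell that $h$ contracts to its attracting point.

\begin{lemma}\label{coset}
Let $S$ be a connected semisimple Lie group with trivial centre, and $S_0$ a subgroup. If a double coset $\Pi=S_0gS_0$ is an open semigroup, then $S_0=S$.
\end{lemma}
\begin{proof}
It is enough to show $\Pi=S$, and for this we may divide by the compact factors. Suppose $\Pi\neq S$, and take $\Lambda$ and $h$ as above. The set $\Lambda$ is $S_0$-invariant. The attracting point $w_0$ of $h$ belongs to $\Lambda$, and it is an interior point because $w_0=hw_0\in\Pi w_0$.

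We use a cross-ratio metric, as in Zimmer \cite{Zim}. Embed the flag manifold in the projective space of a proximal irreducible representation. The open Bruhat cells are then the complements of the hyperplanes $\ker\alpha$, with $[\alpha]$ in the closed orbit of the dual representation. Let $\mathcal A$ be the set of those $[\alpha]$ in this orbit that have no zero on $\Lambda$. It is nonempty, open and $S_0$-invariant. For $w,w'\in\Lambda$ put
\[
\rho(w,w')=\sup_{[\alpha],[\alpha']\in\mathcal A}\log\left|\frac{\alpha(w)\alpha'(w')}{\alpha(w')\alpha'(w)}\right|\in[0,\infty].
\]
This function is $S_0$-invariant. It is positive for $w\ne w'$ because $\mathcal A$ spans the dual space. No limit of elements of $\mathcal A$ vanishes at $w_0$, since all its small translates would have zeros in $\Lambda$. So $\rho(w,w')\to0$ as $w,w'\to w_0$.

Now write $h^k=a_khb_k$ with $a_k,b_k\in S_0$. The sets $a_k(h\Lambda)=h^k\Lambda$ shrink to $w_0$, but they all have the same positive $\rho$-diameter. This is a contradiction.
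\end{proof}

\begin{proposition}\label{solvable}
If $\fg$ is not semisimple, then $G$ has a simply connected solvable subgroup $B=A\ltimes N$ that acts simply transitively on every $\Omega_t$. Here $N$ is nilpotent, $\Ad B$ is triangular over $\R$, and the stabilizer of $o$ is $T$.
\end{proposition}
\begin{proof}
Let $\fr\neq0$ be the radical, and $\pi$ the homomorphism of $G$ onto the adjoint group $S$ of $\fg/\fr$. No $\mu\in O$ vanishes on $\fr$. Otherwise all would, and the ideal $\fr$ would lie in $\fh$. By Proposition \ref{momentum}(1), $\fh+\Ad(g)\fh+\fr=\fg$ for all $g\in\Sigma$. So the double cosets of $\pi(H)$ in $\pi(\Sigma)$ are open. They all meet the connected curve $\pi(\exp t\xi)$, $t>0$, so there is only one. Lemma \ref{coset} gives $\fg=\fh+\fr$.

Let $\fn_0\supset[\fg,\fr]$ be the nilradical. Then $\fh+\fn_0\supset[\fg,\fg]$. A functional that vanishes on $\fh+\fn_0$ is thus an $H$-invariant element of $V^*$, and so a multiple of $F$ on $C^\circ$. By (\ref{positive}) and $r\geq 2$, $F$ is not linear. Hence the functional vanishes on $E$, and by (\ref{generate}) it is zero. Therefore $\fg=\fh+\fn_0$, and the nilradical is transitive on $X$.

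Let $N$ and $B$ be the connected subgroups with Lie algebras $\fn=\fn_0+\ft_u$ and $\fb=\fa\oplus\fn$. Then $B$ is transitive on $\Omega_t$ and triangular on $\fg$. An element of $B$ that fixes a pair lies in a compact subgroup of $G$. So it acts trivially on $\fg$, and hence on $X$. Thus $B\cong\Omega_t$, which is a bundle over $X$ with contractible fibres.
\end{proof}

\section{Explicit formulae}\label{formulae}
In this section we take $B$ as in Proposition \ref{solvable} and show that $X$ is a Siegel extension. The idea of splitting off a Heisenberg ideal is familiar from the work of Piatetski-Shapiro on homogeneous Siegel domains \cite{PS}.

The exponential map of $B$ is bijective. If $B'\supset A$ is a connected subgroup, then $B/B'$ is an affine space on which $B$ acts polynomially, and the orbits of one-parameter subgroups are exponential polynomials with real exponents. In particular, a bounded orbit of a cyclic subgroup is a point.

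Choose an ideal $\R z$ of $\fb$ in the centre of $\fn$. The vector $z\cdot o$ is nonzero and spans a $T$-invariant line. If one element of $\cD$ vanished on it, all would. So none does, and this implies $z\cdot o\in E$. A $T$-invariant line in $E$ has the form $\R e_j$, with $E_{jk}=0$ for all $k>j$. After renumbering and rescaling, $z\cdot o=e_r$.

Put $y_\tau=\exp(\tau z)y$. This is a causal curve and a nonconstant polynomial in $\tau$. By (S2) and Lemma \ref{strict},
\begin{equation}\label{vertical}
\text{$d(x,y_\tau)$ is $0$ for very negative $\tau$, and strictly increasing where positive.}
\end{equation}

We write
\[
E'=\bigoplus_{i\le j<r}E_{ij},\qquad U=\bigoplus_{i<r}E_{ir},\qquad a=1-s_r,\qquad c=\frac a{1-a}>0 .
\]
Choose $\eta\in\fa$ with $\varepsilon_i(\eta)=1$ for $i<r$ and $\varepsilon_r(\eta)=-c$. From now on, weights are eigenvalues of $\eta$. The spaces $E'$, $U$ and $\R e_r$ have weights $1$, $(1-c)/2$ and $-c$. The only weights of $\ft|_E$ are $0$ and $-(1+c)/2$.

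Let $C'=C\cap E'$ and $F'(w)=F(w+e_r)^{1/a}$ for $w\in C'$. If $w+u+se_r\in C$, with $w\in E'$ and $u\in U$, then
\begin{equation}\label{schur}
w\in C',\qquad s\ge0,\qquad F(w+u+se_r)\le F(w+se_r)=F'(w)^as^{1-a}.
\end{equation}
Indeed, the projections onto $E'$ and $\R e_r$ are limits of elements of $\R_+A$, and the equality follows by scaling $e_r$. The subspace $U=\sum_i\ft_{ir}e$ is tangent to the level set of $F$ at $e$, so concavity gives the inequality when $w+se_r=e$. The centralizer of $\eta$ in $\R_+T$ is transitive on the projection of $C^\circ$ to $E'\oplus\R e_r$. This gives the inequality on $C^\circ$, and it extends to $C$ by a limit.

We now construct the base of the extension. Let $\Sigma'=(\Sigma\cap B)\exp(\R z)$. This is an open semigroup in $B$, so it is stable under multiplication by elements of its closure. Let $B'$ be the identity component of the group of invertible elements of $\overline{\Sigma'}$. It contains $T$ and $\exp(\R z)$. Put $X'=B/B'$ and $V'=\fb/\fb'$, and let $x\mapsto x'$ be the projection $X\to X'$. We write $x'\ll y'$ if $x\ll y_\tau$ for some $\tau$. Since $B'\Sigma'B'=\Sigma'$, this does not depend on the lifts $x,y$. The relation is open and transitive.

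\begin{lemma}\label{base}
Let $Z$ be the kernel of the action of $B$ on $X'$.
\begin{enumerate}
\item Diamonds in $X'$ are relatively compact and form a base of the topology. The group $Z$ is connected, and $B/Z$ is simply transitive on the pairs $x'\ll y'$.
\item If $x'\ll y'$, then $Z_x\exp(\R z)$ is transitive on the fibre over $y'$, where $Z_x$ is the stabilizer of $x$ in $Z$. In particular $B'=ZT$.
\item We have $Z\subset N$, and the kernel of $E\to V'$ is $U\oplus\R e_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (\ref{vertical}), any two pairs in $X'$ lift to pairs at the same small positive distance. So $B$ is transitive on them. Suppose that diamonds whose vertices tend to $o'$ keep leaving a compact neighbourhood of $o'$. Projections of geodesics then provide points of these diamonds on the boundary of the neighbourhood. A limit point has the form $go'$ with $g,g^{-1}\in\overline{\Sigma'}$. Such points form a discrete set, so this is impossible for a small neighbourhood. Hence there are arbitrarily small diamonds about $o'$, and all diamonds are relatively compact.

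An element that fixes a pair has bounded orbits on the corresponding diamond. So it fixes this open set pointwise and lies in $Z$. If $\exp\zeta\in Z$, the orbits of $\exp(\R\zeta)$ on $X'$ are bounded, so $\exp(\R\zeta)\subset Z$.

(2) By (\ref{vertical}), two points over $y'$ can be moved by $\exp(\R z)$ to the same positive distance from $x$. The element of $B$ that fixes $x$ and takes one to the other fixes $x'$ and $y'$. So it lies in $Z$.

(3) We first claim that no nonzero $\alpha\in\fa$ acts trivially on $V'$. If $\alpha$ does, its centralizer in $N$ is transitive on $X'$, since orbits of unipotent groups are closed. Then $\exp(\R\alpha)$ fixes a point $y$ with $o'\ll y'$. It acts on the points $y_\tau$ by multiplying $\tau$ by positive constants, and it preserves $d(o,y_\tau)$. By (\ref{vertical}) it fixes a pair in $\Omega$, so $\alpha=0$. An element of $\fb'$ has the same eigenvalues on $V'$ as its component in $\fa$. Hence $\fz\subset\fn$.

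By (2), the image of $E$ in $V'$ is $B'$-invariant. Suppose a subspace of $\fb$ maps onto this image, and let $\mathfrak q$ be the subalgebra it generates. Then $\mathfrak q+\fb'$ is a subalgebra. By (\ref{generate}),
\begin{equation}\label{generate2}
\mathfrak q+\fb'=\fb .
\end{equation}

The set of $\zeta$ with $\exp(\R_+\zeta)\subset\overline{\Sigma'}$ is a closed convex cone whose largest subspace is $\fb'$, and it contains all lifts of vectors of $C$. So the image of $C$ in $V'$ has pointed closure. Let $E_0$ be the kernel of $E\to V'$. It is $T$-invariant and contains $e_r$. Suppose $e_j\in E_0$. Then $E_{jk}=\ft_{jk}e_j\subset E_0$ for $k>j$. For $i<j$, $l\in\ft_{ij}$ and $\delta>0$ we have
\[
\delta\exp(\pm l/\delta)e_i=\delta e_i\pm le_i+l^2e_i/(2\delta)\in C .
\]
Letting $\delta\to0$ in $V'$, we get $E_{ij}\subset E_0$. In particular $U\subset E_0$.

If $E_0$ were larger than $U\oplus\R e_r$, it would meet some $E_{ij}$ with $j<r$, and so contain $e_j$. Take $\alpha\in\fa\setminus\{0\}$ with $\varepsilon_i(\alpha)=0$ for $i\ne j,r$. It acts trivially on $E/E_0$. Applying (\ref{generate2}) to lifts that commute with $\alpha$, we see that it acts trivially on $V'$. This contradicts the claim.
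\end{proof}

By (\ref{generate2}), all weights of $V'$ are positive integers. Fix $\vartheta\in\fb$ of weight $1$ with $\vartheta\cdot o=e-e_r$. Since $F(e)=1$, we have $o\ll\exp(\vartheta+z)o$, and hence $o'\ll\exp(\vartheta)o'$. Put $L=\fz\cap\ft$. A bar will denote the image in $\bar\fz=\fz/\R z$. We define the \emph{level} of a weight vector of $\bar\fz$ to be its weight plus $c/2$.

The next lemma is the crucial step. It depends on the inequality $c>0$.

\begin{lemma}\label{heisenberg}
The algebra $\fz$ is a Heisenberg algebra, that is, $[\zeta,\zeta']=\omega(\zeta,\zeta')z$ for a symplectic form $\omega$ on $\bar\fz$. The form $\omega$ pairs opposite levels. The negative levels span $\bar L$, and the positive levels span a complementary $B$-invariant Lagrangian subspace.
\end{lemma}
\begin{proof}
Let $D$ be the operator induced by $\ad\vartheta$ on $\bar\fz$. It raises levels by one. Put $y=\exp(\vartheta)o$. We claim that
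\begin{equation}\label{transverse}
\bar\fz=\bar L\oplus e^D\bar L .
\end{equation}
The sum is all of $\bar\fz$ by Lemma \ref{base}(2). If $l\in L$ has its image in $e^D\bar L$, then $\exp(\R l)$ fixes $o$ and acts on the points $y_\tau$ by translating $\tau$. By (\ref{vertical}) it fixes them, so $l=0$.

For $l\in L$, the vector $[l,\vartheta]\cdot o$ lies in the kernel of $E\to V'$. Hence $D\bar L$ has level $1/2$ modulo $\bar L$. By (\ref{transverse}), some power of $D$ takes any given nonzero element of $\bar L$ out of $\bar L$, and the spaces $D^j\bar L$ span $\bar\fz$. It follows that the levels of $\bar L$ are among $-\frac12,-\frac32,\dots$, and those of $\bar\fz/\bar L$ are among $\frac12,\frac32,\dots$.

Decompose $\bar\fz$ into Jordan chains of $D$ consisting of weight vectors. By (\ref{transverse}), exactly half of each chain has negative level, so each chain is symmetric about level $0$. Thus $\bar\fz$ is an $\mathfrak{sl}_2$-module in which $D$ is the raising operator and twice the level is the $\mathfrak{sl}_2$-weight.

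The bracket of $\bar\fz$ is an element of the module $\operatorname{Hom}(\bar\fz\otimes\bar\fz,\bar\fz)$. It is killed by $D$, because $D$ is a derivation. It has level $c/2-c=-c/2<0$, because it adds weights. In a finite-dimensional module the raising operator is injective on negative levels. So this bracket is zero, and the bracket of $\fz$ has the stated form for some alternating form $\omega$. This form is killed by $D$ and has level $0$, so it is $\mathfrak{sl}_2$-invariant.

Let $l\in L$ be nonzero and of level $-1/2$. Then $le=[l,\vartheta]\cdot o\ne0$. If $\omega(l,Dl)$ were zero, we would have $l^2e=0$, and $C$ would contain the line $\exp(\R l)e$. Hence $\omega(l,Dl)\neq0$. Consequently, a graded, $D$-invariant, isotropic subspace has no negative levels. The radical of $\omega$ is such a subspace and is an $\mathfrak{sl}_2$-submodule, so it is zero. The group $B$ is triangular and preserves $\omega$ up to factors, so it preserves some Lagrangian subspace. By the same observation, this subspace is the span of the positive levels.
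\end{proof}

Choose a graded complement $W\supset L$ of $\R z$ in $\fz$. Then $W=L\oplus M$, where $M$ corresponds to the positive levels. We use the subscript $+$ for the sum of the spaces of positive weight, and put
\[
\fp=\{\zeta\in\fb_+:[\zeta,W]\subset W\},\qquad P=\exp\fp .
\]
This is a graded subalgebra of $\fn$, and $[\fp,M]\subset M$.

\begin{lemma}\label{coordinates}
The map $(p,u,s)\mapsto\exp(u+sz)p\,o$ is a diffeomorphism of $P\times M\times\R$ onto $X$, and it identifies $X'$ with $P$. In the resulting decomposition $V=\fp\oplus M\oplus\R z$ we have $E'\subset\fp$ and $U\subset M$.
\end{lemma}
\begin{proof}
Let $\zeta\in\fb'$ have positive weight. The image of $[\zeta,\vartheta]$ in $V'$ lies in the image of $E$, which has weight $1$, and so it is zero. Thus $\fb'_+$ is invariant under $\ad\vartheta$ and fixes the pair $o'\ll\exp(\vartheta)o'$. Hence $\fb'_+=\fz_+$.

For a weight vector $\zeta\in\fb_+$, the $z$-component of $[\zeta,\cdot]$ on $W$ equals $\omega(w,\cdot)$ for a unique $w\in W$. This $w$ has the same weight, and $\zeta-w\in\fp$. Therefore $\fb_+=\fp\oplus\fz_+$, and $\fp$ maps bijectively onto $V'$. So $\fp\oplus M\oplus\R z$ is a subalgebra complementary to $\ft_u$ in the nilpotent algebra $\fn$, and the corresponding group is simply transitive on $X$. The sets on which $p$ is constant are the $Z$-orbits, that is, the fibres over $X'$.

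The space $U$ maps to zero in $V'$ and its weight differs from $-c$, so $U\subset M$. Write $w\in E'$ as $w_0+u$, with $w_0\in\fp$ and $u\in M$ of weight $1$. If $u\ne0$, choose $l\in L$ of weight $-1-c$ with $\omega(l,u)\ne0$. The element $[l,w_0]\in W$ has level $-c/2$, so it lies in $L$. Hence $lw=\omega(l,u)e_r\neq0$. But $-1-c$ is not a weight of $\ft|_E$. So $u=0$.
\end{proof}

\begin{proposition}\label{extension}
The space $X'$ carries a distance $d'$ for which it is a simply connected two-point homogeneous spacetime, and $X$ is a Siegel extension of it. Any two points of $X'$ have a common point in their futures.
\end{proposition}
\begin{proof}
Let $d'(p,q)$ be the supremum of $\int F'(\sigma^{-1}\dot\sigma)$ over the Lipschitz curves $\sigma$ in $P$ from $p$ to $q$ with $\sigma^{-1}\dot\sigma\in C'$. If there are none, let it be $0$. The velocity of a curve $(p,u,s)$ in $X$, translated to $o$, is $(p^{-1}\dot p,\Ad(p)^{-1}\dot u,\dot s)$. So Lemma \ref{cone}, (\ref{schur}) and H\"older's inequality give
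\begin{equation}\label{holder}
d\bigl((p,u,s),(q,v,t)\bigr)\le d'(p,q)^a(t-s)_+^{1-a}.
\end{equation}
Equality holds when $u=v=0$. To see this, lift a curve in $P$ by taking its $M$-coordinate zero and $\dot s$ proportional to $F'(\sigma^{-1}\dot\sigma)$.

It follows that $d'$ is finite and continuous, and that $d'(p,q)>0$ exactly when $p\ll q$ in the earlier sense. Condition (S1) is clear, and (S2), (S3) follow from Lemma \ref{base}(1). The geodesic from $(p,0,0)$ to $(q,0,1)$ projects to a curve of length $d'(p,q)$, which gives (S4). The group $B'=ZT$ acts on the image of $E$ in $V'$ through the centralizer of $\eta$ in $T$. This centralizer preserves $E'$, $\R e_r$ and $F$. So $B'\cap N$ preserves $F'$, and $A$ multiplies it by constants. Thus $B$ acts on $X'$ by homotheties. It is transitive on all pairs, so $X'$ is two-point homogeneous. As $t\to\infty$, the homotheties $\exp(-t\eta)$ move any two points into a given diamond about $o'$. So these points have a common point in their futures.

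Identify $L$ and $M$ with $\R^m$ so that $\omega(l,u)=2\langle l,u\rangle$. For $p\in P$, the subspace $\Ad(p)L\subset W$ is Lagrangian and complementary to $M$. Hence
\[
\Ad(p)L=\{l-\Phi(p)l:l\in L\}
\]
for a smooth map $\Phi:P\to\Sym_m$. Its image in $\bar\fz$ is the image of the isotropy algebra in $\fz$ of any point over $p$. This family of Lagrangian subspaces is therefore $B$-equivariant. Since $B$ preserves $\bar M$ and multiplies $\omega$ by positive constants, it acts on these graphs as in the second part of (\ref{datum}). By (\ref{transverse}) and transitivity, $\Phi(q)-\Phi(p)$ is invertible whenever $p\ll q$.

The group $\exp(M\oplus\R z)$ acts by translations in $u$ and $s$. For $l\in L$ we have
\[
\exp l=\exp\bigl(\Phi(p)l+\langle\Phi(p)l,l\rangle z\bigr)\exp\bigl(l-\Phi(p)l\bigr),
\]
and the last factor fixes $p\,o$. So $\exp l$ acts by (\ref{boost}). These maps preserve both $d$ and the expression (\ref{siegel}), and they move any pair over $p\ll q$ to one with $u=v=0$. There the two agree. Hence $d$ is given by (\ref{siegel}). Finally, (\ref{holder}) shows that $d=0$ whenever $t\le s$. This forces $\Phi(q)-\Phi(p)$ to be positive definite.
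\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
One implication was proved in Section \ref{easy}. For the other, assume first that $X$ is simply connected, and use induction on the dimension. If $r=1$, then $X$ is the line. If $\fg$ is semisimple, we apply Proposition \ref{semisimple} and Lemma \ref{lorentzian}. Note that Minkowski space is the extension of the line by $\Phi(t)=tI$ and $a=1/2$. In the remaining case, Proposition \ref{extension} shows that $X$ is a Siegel extension of a space $X'$ to which the induction hypothesis applies. Antipodal points of de Sitter space have disjoint futures, so $X'$ is not a covering of de Sitter space. Hence $X'$ and $X$ are Siegel spacetimes.

In general we apply this to $\tilde X$. If $\tilde X$ is a Siegel spacetime, then $X=\tilde X$ by Proposition \ref{construction} and Lemma \ref{cover}. Otherwise $\tilde X$ is, after rescaling, the universal cover of $\dS_n$. A deck transformation of $\tilde X\to X$ induces an element $j\in O(1,n)$ that commutes with the connected group obtained by lifting $G$. In this group the stabilizer of $x\in\dS_n$ is transitive on the future unit vectors in $x^\perp$, so it fixes only the points $\pm x$. Hence $j=\pm1$. Since $-1$ reverses time, $j=1$. Thus $X$ covers $\dS_n$.
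\end{proof}

\section{Applications, examples and final remarks}
We first deduce the characterization of the spaces of constant curvature.

\begin{proof}[Proof of Theorem \ref{three}]
The listed spaces are three-point homogeneous, as noted in Section \ref{easy}. Conversely, let $X$ be three-point homogeneous. Then it is two-point homogeneous, and we may assume $n\ge2$. Let $o$ be the midpoint of a pair $x\ll y$, and $v$ the unit tangent vector of the geodesic at $o$. The stabilizer $\hat K$ of $(x,y)$ in $\hat G$ is compact. It fixes $o$ and $v$, and it preserves the kernel $V_0\subset V$ of $\mu(o,y)$.

Linearize the action of $\hat K$ near $o$. By assumption, $w\mapsto(d(x,w),d(w,y))$ induces a continuous injection of a neighbourhood of the origin in $\R\times V_0/\hat K$ into the half-plane $\{s+t\le d(x,y)\}$. The origin goes to a boundary point. So $V_0/\hat K$ is one-dimensional, and by invariance of domain it is not a line. Hence $\hat K$ is transitive on the unit sphere of $V_0$.

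By (\ref{generate}), $E\ne\R v$. Therefore $E=V$, and $C$ is a circular cone with axis $\R v$. Let $q$ be a Lorentzian form with this future cone. The differential of $\log(F^2/q)$ is an $\R_+H$-invariant one-form on $C^\circ$. At $v$ it is $\hat K$-invariant and kills $v$, so it vanishes there. Hence it vanishes everywhere, and $X$ is Lorentzian. We conclude by Lemma \ref{lorentzian} and the last paragraph of the preceding proof.
\end{proof}

The proof of the main theorem also identifies the Finsler examples.

\begin{corollary}
Let $X$ be a two-point homogeneous spacetime whose cone $C$ spans the tangent space. Then $X$ is homothetic to a covering of de Sitter space, or $X$ is isometric to the vector space $V$ with $d(x,y)=F(y-x)$ for $y-x\in C$ and $d(x,y)=0$ otherwise. Here $C^\circ$ is a homogeneous convex cone.
\end{corollary}
\begin{proof}
Only the case of Section \ref{formulae} needs attention. If $E=V$, then $\fp=E'$ and $M=U$ each have a single weight. So $[\fp,\fp]=0$ and $[\fp,M]=0$, and the simply transitive group of Lemma \ref{coordinates} is a vector group. The formula follows from Lemma \ref{cone} and Jensen's inequality.
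\end{proof}

Let us give some examples. Extending the line by $\Phi(t)=tI$ with $a\ne1/2$ gives the spacetimes of Bogoslovsky \cite{Bog}. Next, consider $\Sym_k$ with $d(A,B)=\det(B-A)^{1/k}$ for $A<B$. By the Schur complement formula, it is the extension of $\Sym_{k-1}$ by the identity map, with $a=(k-1)/k$.

For a nonlinear example, let $m\ge2$ and put
\[
\Phi(t)=\int_0^t\nu(\tau)\nu(\tau)^t\,d\tau,\qquad \nu(\tau)=(1,\tau,\dots,\tau^{m-1})^t .
\]
An affine change of $\tau$ transforms $\nu$ linearly. So (\ref{datum}) holds for the group of increasing affine maps of the line, and we obtain a two-point homogeneous spacetime of dimension $m+2$, with coordinates $(t,u,s)$. For nearby chronologically related points and $l\perp\nu(t)$, formula (\ref{siegel}) gives
\[
\langle l,\Delta u\rangle^2\le\Delta s\,\langle\Delta\Phi\,l,l\rangle=O(\Delta s\,\Delta t^3).
\]
Hence every causal curve satisfies $\dot u\in\R\nu(t)$, and the cones lie in a subbundle of rank three. The quadratic form in (\ref{siegel}) is here the least value of $\int\varphi^2\,dt$ subject to $\dot u=\varphi\nu$. For $m=2$ it is, up to a change of variables, the exponent in Kolmogorov's heat kernel \cite{Kol}. The coordinate $s$ records this action, as in Eisenhart's lift of a mechanical system \cite{Eis}.

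We end with two remarks on the scope of the results. Theorem \ref{main} describes all two-point homogeneous spacetimes recursively, but it does not decide when two sequences of extensions give isometric spaces. Also, global hyperbolicity is part of our definition, so spaces such as anti-de Sitter space, where $d$ takes infinite values, are not covered.

\end{document}
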